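\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\Sym}{{\rm Sym}}
\newcommand{\defect}{{\rm def}}
\newcommand{\Defect}{{\rm Def}}
\newcommand{\Id}{{\rm Id}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\SP}{{\rm Sp}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator*{\Pro}{\mathbb{P}}
\DeclareMathOperator{\Mean}{Mean}

\title[Stability of irreducible lattices]{Irreducible lattices with a Kazhdan factor\\ are stable in permutations}
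\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be a finitely presented irreducible lattice in a product of at least two non-compact simple groups over local fields, one of which has property (T). We prove that $\Gamma$ is flexibly stable in permutations, with a \textbf{linear} rate. Thus every finite complex with fundamental group $\Gamma$ is a cocycle expander with permutation coefficients. The theorem covers $\SL_3(\ZZ[1/p])$, $\SL_3(\ZZ[\sqrt2])$, irreducible lattices in $\SP(2,1)\times\SP(2,1)$, and lattices without property (T). It implies that Deligne's central extensions of $\SP_4(\ZZ[1/p])$ are not sofic.
\end{abstract}

\maketitle

\section{\textbf{Introduction}}

To test whether a tuple of permutations defines an action of a finitely presented group, pick a relation and a point at random, and check that the relation fixes the point. The group is \emph{stable} if tuples that usually pass this test are close to actions. Chapman and Lubotzky \cite{CL1} identified this problem with two others, the testing of coverings and the testing of $1$-cocycles with permutation coefficients. In their dictionary, a linear stability rate is a form of high dimensional expansion.

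Much of the interest in these problems concerns lattices in semisimple groups. Bowen--Burton \cite{BB} and Gohla--Thom \cite{GT} showed that the stability of suitable higher rank lattices would produce non-sofic groups, and this is a main motivation of \cite{CL2}. A non-sofic group has since been found by other means \cite{OA}, and Thom \cite{Th} proved that $\SL_d(\ZZ)$ is stable for $d\geq6$ and that $\SP_{2g}(\ZZ)$ is stable for $g\geq5$. His proof uses root subgroups and bounded generation, and it needs enough rank for the root subgroups to be central in Kazhdan subgroups.

This paper treats irreducible lattices in groups with more than one simple factor. We show that a single Kazhdan factor suffices for stability, whatever the ranks of the factors are and whether or not the lattice is cocompact.

\subsection*{Homomorphism stability}
We use the conventions of \cite{CL1}. Let $\Gamma\cong\langle S|R\rangle$ be a finite presentation. For finite sets $V\subseteq Z$ and permutations $\sigma\in\Sym(V)$, $\tau\in\Sym(Z)$, put
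\[
d_h(\sigma,\tau)=1-\frac{|\{v\in V\mid\sigma v=\tau v\}|}{|Z|}.
\]
The distance between two maps defined on $S$ is the average of $d_h$ over $S$. The \emph{local defect} and \emph{global defect} of $f\colon S\to\Sym(V)$ are
\[
\defect(f)=\Pro_{r\in R,\,v\in V}[f(r)v\neq v],\qquad
\Defect(f)=\inf_\psi d_h(f,\psi|_S),
\]
where $\psi$ runs over the actions of $\Gamma$ on finite sets containing $V$. The group is \emph{stable} (flexibly, in permutations \cite{BL}) if $\defect(f_n)\to0$ implies $\Defect(f_n)\to0$. The rate is \emph{linear} if $\Defect\leq C\cdot\defect$ for some constant $C$.

\subsection*{Irreducible lattices}
By a \emph{simple factor} we mean one of the following:
\begin{itemize}
\item a connected non-compact simple Lie group with finite center, not necessarily linear;
\item the $k$-points of a simply connected, absolutely almost simple, isotropic algebraic group over a non-archimedean local field $k$.
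\end{itemize}
A lattice $\Gamma$ in a product $G=G_1\times\dots\times G_d$ of simple factors is \emph{irreducible} if $\Gamma G_i$ is dense in $G$ for every $i$.

\subsection*{Our results}

\begin{thm}\label{thm:main}
Let $G$ be a product of $d\geq2$ simple factors, at least one of which has property (T). Let $\Gamma<G$ be an irreducible lattice with a finite presentation $\langle S|R\rangle$. Then there is a constant $C$ such that
\[
\Defect(f)\leq C\cdot\defect(f)
\]
for every finite set $V$ and every $f\colon S\to\Sym(V)$.
\end{thm}

In characteristic zero these lattices are always finitely presented. By Theorems 1.1 and 1.3 of \cite{CL1}, we obtain the following.

\begin{cor}
Let $\cX$ be a finite connected polygonal complex whose fundamental group is as in Theorem \ref{thm:main}. Then $\cX$ is covering stable and cocycle stable with a linear rate. That is, its cocycle Cheeger constant $h_1(\cX,\Sym)$ is positive.
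\end{cor}

The theorem has two further consequences, which are derived in Section \ref{sec:examples}.

\begin{cor}\label{cor:examples}
The following groups are stable with a linear rate.
\begin{enumerate}
\item $\SL_d(\mathcal O)$ for $d\geq3$ and $\SP_{2g}(\mathcal O)$ for $g\geq2$, where $\mathcal O$ is a ring of $S$-integers in a number field with infinitely many units. Examples are $\SL_3(\ZZ[1/p])$ and $\SL_3(\ZZ[\sqrt2])$.
\item Irreducible lattices in $\SP(k,1)\times\SP(k,1)$, for $k\geq2$.
\item ${\rm Spin}(4,1)(\ZZ[1/p])$ for an odd prime $p$. This group does \textbf{not} have property (T).
\end{enumerate}
\end{cor}

\begin{cor}\label{cor:sofic}
Let $g\geq2$, $q\geq3$, and let $p$ be a prime. The preimage of $\SP_{2g}(\ZZ[1/p])$ in the connected $q$-fold cover of $\SP_{2g}(\RR)$ is not sofic.
\end{cor}

For $g\geq5$, Corollary \ref{cor:sofic} already follows from \cite{Th}.

\begin{rem}
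Irreducibility cannot be dropped. The group $F_2\times F_2$ is not stable \cite{Io}, and stability passes to direct factors. So $\SL_3(\ZZ)\times F_2\times F_2$ is not stable, although it is a lattice in $\SL_3(\RR)\times\SL_2(\RR)^2$.
\end{rem}

\subsection*{The method and earlier work}
Write $G=H\times H'$, where $H$ is a Kazhdan factor. An almost action of $\Gamma$ on $V$ induces an almost action of $G$ on $G/\Gamma\times V$. Using property (T), we lift an element of $H'$ to a transformation $\Theta$ \emph{all} of whose powers almost commute with $H$. After averaging, $H$ commutes with $\Theta$ exactly. A relation of $H$ then holds or fails on an entire ergodic component of $\Theta$. There are finitely many components, and $H$ almost permutes them. The key point is that a simple factor cannot almost act on a finite set in a non-trivial way (Proposition \ref{prop:finite}). This produces one giant component, on which $H$, and then $G$, act exactly.

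Several tools are adapted from earlier work. Lemma \ref{lem:repair} and Claim \ref{claim:kun} are versions, for locally compact groups, of arguments of Kun \cite{Ku}. Repairing the graph of an almost automorphism, and forming a group from the repaired maps, is due to Kun--Thom \cite{KT}; see also \cite{AT}. Lemma \ref{lem:Z} extends to bundles the cyclic case of a theorem of Becker--Chapman \cite{BC}. The closest work is \cite[Section 2]{Th}, itself inspired by \cite{BJ}. There these tools are combined to lift a central element of a discrete Kazhdan group and to average over its powers. Studying a lattice in a product by induction follows Shalom \cite{Sh}, and was done for approximate unitary representations by Dogon--Vigdorovich \cite{DV}. The rescaling in Section \ref{sec:linear} is a non-linear analogue of an ultrapower argument of Bader--Sauer \cite{BS}.

Section \ref{sec:induction} sets up induction and descent. Sections \ref{sec:repair} and \ref{sec:finite} contain the two main tools. We prove stability under an ergodicity assumption in Section \ref{sec:ergodic}, remove the assumption in Section \ref{sec:stability}, and obtain the linear rate in Section \ref{sec:linear}.

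\section{\textbf{Inducing almost homomorphisms}}\label{sec:induction}

Fix $\Gamma<G=H\times H'$ as in Theorem \ref{thm:main}, with $H$ a simple factor that has property (T). Most objects below depend on an index $n$, which we usually suppress. Limits, $o(1)$ and the word \emph{bounded} refer to $n\to\infty$. Functions on a group are \emph{locally bounded} if they are bounded on each compact set, uniformly in $n$. Null sets are ignored.

\subsection{Standard facts}

\begin{fact}\label{fact:simple}
Let $L$ be a simple factor.
\begin{enumerate}
\item $L$ is unimodular, its center is finite, and every proper normal subgroup of the abstract group $L$ is central \cite[Chapter I]{Ma}.
\item $L$ has a compact symmetric identity neighborhood $Q$ which \emph{presents} it: the generators are the elements of $Q$, and the relations are $g\cdot h=gh$ for $g,h,gh\in Q$. The same holds for products of simple factors \cite[Chapter 8]{CH}.
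\item In an ergodic probability measure preserving action of $L$, every element that generates an unbounded subgroup is ergodic \cite{HM}.
\item If $L$ is defined over a non-archimedean field $k$, there is a continuous homomorphism $\SL_2(k)\to L$ with finite kernel \cite[Th\'eor\`eme 7.2]{BT}.
\end{enumerate}
\end{fact}

If $\Gamma_0<\Gamma$ has finite index, then $\overline{\Gamma_0G_i}$ has finite index in $G$, so it equals $G$. Hence every $G_i$ is ergodic on $G/\Gamma_0$.

Let $\mu$ be the normalized Haar measure on an open, relatively compact, symmetric identity neighborhood that generates $H$. Write $\mu^r$ for its convolution powers.

\begin{fact}[{\cite[Chapters 2 and 6]{BHV}}]\label{fact:T}
There is $\lambda<1$ such that $\|\pi(\mu)\|\leq\lambda$ for every continuous orthogonal representation $\pi$ of $H$ without non-zero invariant vectors. Every continuous $1$-cocycle of $H$ in a continuous orthogonal representation is a coboundary.
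\end{fact}

\begin{defn}
A \emph{family} on a finite measure space $(X,m)$ is a jointly measurable collection of measure preserving bijections $T(g)$, $g\in H$. The \emph{boundary} of $A\subseteq X$ is
\[
\partial A=\int m\{x\in A\mid T(g)x\notin A\}\,d\mu(g)=\frac12\int m(T(g)A\triangle A)\,d\mu(g).
\]
\end{defn}

If $T$ is an ergodic action, Fact \ref{fact:T} gives
\begin{equation}\label{eq:cheeger}
\partial A\geq\tfrac{1-\lambda}{2}\,m(A)\qquad\text{whenever } m(A)\leq\tfrac12m(X).
\end{equation}

\begin{rem}\label{rem:spread}
Suppose that measurable functions $\ell_n\colon H\to[0,\infty)$ satisfy $\ell(gh)\leq\ell(g)+\ell(h)+\eps(g,h)$, where $\eps$ is locally bounded and tends to $0$ pointwise. If $\int\ell\,d\mu\to0$, then $\ell\to0$ pointwise. Indeed, $\int\ell\,d\mu^r\to0$ for every $r$ by induction. Now write $g=(gh^{-1})h$ with $h\sim\mu$. For $g$ in a compact set, the law of $gh^{-1}$ is dominated by a fixed multiple of a fixed $\mu^r$. This also shows that $\ell\to0$ uniformly on compact sets if $\eps$ does.
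\end{rem}

\subsection{Lifts}
Let $B=G/\Gamma$, with its invariant probability measure. Let $|\cdot|_G$ be the word length for a compact generating neighborhood of $G$, and $|\cdot|$ the word length of $\Gamma$. Choose a Borel section $s\colon B\to G$ which picks a shortest element in each coset. Define the cocycle $c\colon G\times B\to\Gamma$ by $gs(b)=s(gb)c(g,b)$. The next claim is well known, cf.\ \cite[Section 2]{Sh}.

\begin{claim}\label{claim:integrable}
The function $I(g)=\int_B|c(g,b)|\,db$ is locally bounded.
\end{claim}

\begin{proof}
An irreducible lattice in a semisimple group of total rank at least $2$ is quasi-isometrically embedded \cite{LMR}. This is not affected by finite central extensions. Hence $|c(g,b)|$ is at most a constant times $1+|g|_G+|s(b)|_G+|s(gb)|_G$.

Let $\beta_r$ be the measure of $\{b\mid|s(b)|_G>r\}$, and let $r_0$ bound the length on the support of $\mu$. By \eqref{eq:cheeger}, $\beta_{r-r_0}-\beta_r\geq\frac{1-\lambda}2\beta_r$ for large $r$. So $\beta_r$ decays exponentially.
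\end{proof}

For a finite set $V$, let $\Omega=B\times V$. Give every point of $V$ the same weight $w$, and let $m$ be the product measure. We take $w=1/|V|$ except in Section \ref{sec:linear}. The results of this section and the next hold for any weights, unless stated otherwise.

\begin{defn}
A \emph{lift} of $g\in G$ is a map $(b,v)\mapsto(gb,\sigma(b)v)$, where $\sigma\colon B\to\Sym(V)$ is measurable. A \emph{partial lift} is the restriction of a lift to a measurable set. For two lifts of $g$, let $d(\theta,\theta')=m\{x\mid\theta x\neq\theta'x\}$.
\end{defn}

The lifts form a Polish group, and $d$ is invariant under multiplication on either side. The graph of a partial lift of $g$ lies in
\[
\Omega^g=\{((b,v),(gb,v'))\}\cong B\times V\times V.
\]
We give each pair $(v,v')$ weight $w$, so a graph has the same measure as its domain. The graphs of partial lifts are exactly the measurable subsets of $\Omega^g$ with at most one point in each row $\{(x,\cdot)\}$ and each column $\{(\cdot,y)\}$.

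A map $\varphi\colon\Gamma\to\Sym(V)$ with $\varphi(1)=\Id$ \emph{induces} the lifts
\[
T(g)(b,v)=(gb,\varphi(c(g,b))v).
\]
If $\varphi$ is a homomorphism, then $T$ is an action of $G$, and $H$ is ergodic on $B\times O$ for each $\varphi$-orbit $O$.

A sequence of such maps is an \emph{asymptotic homomorphism} if $d_h(\varphi(\gamma\gamma'),\varphi(\gamma)\varphi(\gamma'))\to0$ for all $\gamma,\gamma'$. In this case, with $w=1/|V|$,
\begin{equation}\label{eq:almost}
d(T(g)T(h),T(gh))\to0\qquad\text{uniformly on compact subsets of }G\times G.
\end{equation}
To see this, take $B_0\subseteq B$ of measure close to $1$ with $s(B_0)$ relatively compact. When $b,hb,ghb\in B_0$ and $g,h$ lie in a compact set, only finitely many values of $c$ occur.

Fix a shortest word in $S$ for every element of $\Gamma$. This extends any $f\colon S\to\Sym(V)$ to a map $\varphi$ on $\Gamma$. If $\defect(f)\to0$, then $\varphi$ is an asymptotic homomorphism and $d_h(f,\varphi|_S)\to0$.

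\subsection{Descent}

\begin{claim}\label{claim:descent}
Let $\varphi\colon\Gamma\to\Sym(V)$ and $\psi\colon\Gamma\to\Sym(Z)$ be sequences of maps sending $1$ to $\Id$, and let $T$ be induced by $\varphi$. Let $F\colon B\times V\to Z$ be measurable. Assume that
\[
m\{(b,v)\mid F(T(g)(b,v))\neq\psi(c(g,b))F(b,v)\}
\]
is locally bounded in $g\in G$ and tends to $0$ for every $g$. Then there are $b_n\in B$ such that $j=F(b_n,\cdot)$ satisfies
\[
w\,|\{v\mid j(\varphi(\gamma)v)\neq\psi(\gamma)j(v)\}|\to0\qquad\text{for all }\gamma\in\Gamma.
\]
If $w=1/|V|$, then also $m\{(b,v)\mid F(b,v)\neq j(v)\}\to0$.
\end{claim}

\begin{proof}
Put $\Delta_\gamma(b,b')=w|\{v\mid F(b',\varphi(\gamma)v)\neq\psi(\gamma)F(b,v)\}|$. For fixed $b$, the map $(b',\gamma)\mapsto g=s(b')\gamma s(b)^{-1}$ is a measure preserving bijection $B\times\Gamma\to G$, and $gb=b'$, $c(g,b)=\gamma$. So $\int_{B_0\times B_0}\Delta_\gamma\to0$ whenever $s(B_0)$ is relatively compact.

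Fix such a $B_0$ of positive measure, and choose $b_n\in B_0$ with $\int_{B_0}\Delta_1(b_n,b)\,db\to0$. The first assertion follows by averaging
\[
\Delta_\gamma(b_n,b_n)\leq\Delta_1(b_n,b)+\Delta_\gamma(b,b')+\Delta_1(b',b_n)
\]
over $b,b'\in B_0$. For the second, average $\Delta_1(b_n,b')\leq\Delta_1(b_n,b)+\Delta_1(b,b')$ over $b\in B_0$ and over $b'$ in larger and larger sets of the same kind, and use $\Delta_1\leq1$.
\end{proof}

\section{\textbf{Repairing sets and graphs}}\label{sec:repair}

In the next lemma the measures $m(A)$ need not be bounded. This will matter in Section \ref{sec:linear}.

\begin{lem}\label{lem:repair}
There is a constant $C_0$, depending only on $\lambda$, with the following property. Let $T$ be a sequence of families on spaces $(X,m)$, and let $A\subseteq X$. Assume that $m(T(g)A\triangle A)$ is locally bounded, and that for every compact $Q\subseteq H$,
\begin{equation}\label{eq:onA}
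\int_{Q\times Q}m\{x\in A\mid T(g)T(h)x\neq T(gh)x\}\,dg\,dh\to0.
\end{equation}
Then there are sets $A'\subseteq X$ with $\partial A'\to0$ and $m(A\triangle A')\leq C_0\,\partial A+o(1)$.
\end{lem}

\begin{proof}
It suffices to find $A'$ along a subsequence of any given subsequence. So assume that $\partial A\to\beta$, and that the functions $m(T(g)A\triangle A)$ converge weak-$*$ on compact sets to a function $\Psi(g)$.

Let $T(g)$ act on $L^2(X)$ by push-forward. For a bounded, compactly supported real function $\nu$ on $H$, put $T(\nu)=\int\nu(g)T(g)\,dg$. If $\nu$ and $\nu'$ have integral $0$, then
\begin{align*}
\langle T(\nu)1_A,T(\nu')1_A\rangle&=-\frac12\iint m(T(g)A\triangle T(h)A)\,\nu(g)\nu'(h)\,dg\,dh\\
&\longrightarrow-\frac12\iint\Psi(h^{-1}g)\,\nu(g)\nu'(h)\,dg\,dh,
\end{align*}
where \eqref{eq:onA} was applied to the pairs $(h,h^{-1}g)$. The limit is a positive semidefinite form. It is invariant under left translations, and $L^1$-continuous on functions supported in a fixed compact set. It therefore defines a continuous orthogonal representation $\pi$ of $H$.

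Identify measures with their densities. By Fact \ref{fact:T}, the cocycle $g\mapsto g\mu-\mu$ equals $\pi(g)\zeta-\zeta$ for some $\zeta$ orthogonal to the invariant vectors. Hence
\[
\mu^r-\mu=\pi(\mu)^{r-1}\zeta-\zeta,\qquad g\mu^r-\mu^r=(\pi(g)-1)\pi(\mu)^{r-1}\zeta.
\]
By \eqref{eq:onA}, $T(\mu^2)1_A-T(\mu)^21_A\to0$ in $L^2$. Therefore
\[
(1-\lambda)\|\zeta\|\leq\|\mu^2-\mu\|\leq\limsup\|T(\mu)1_A-1_A\|_2\leq\sqrt{2\beta}.
\]
Fix $r$, and let $F=T(\mu^r)1_A$. Using \eqref{eq:onA} once more, we get
\[
\limsup\|F-1_A\|_2\leq\frac{3\sqrt{2\beta}}{1-\lambda},\qquad
\limsup\int\|T(g)F-F\|_2^2\,d\mu(g)\leq4\lambda^{2r-2}\|\zeta\|^2.
\]

Let $A_t=\{F>t\}$ for $t\in[\frac13,\frac23]$. Then $m(A\triangle A_t)\leq9\|F-1_A\|_2^2$. Some such $t$ can separate $F(x)$ from $T(g)F(x)$ only if $F(x)\in(\frac14,\frac34)$, or if the two values differ by at least $\frac1{12}$. The first case occurs on a set of measure at most $16\|F-1_A\|_2^2$. By Cauchy--Schwarz,
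\[
\int_{1/3}^{2/3}m(T(g)A_t\triangle A_t)\,dt\leq4\|F-1_A\|_2\|T(g)F-F\|_2+12\|T(g)F-F\|_2^2.
\]
So for suitable $t=t_n$, we can make $\limsup\partial A_t$ as small as we wish by taking $r$ large. A diagonal choice of $r$ finishes the proof, with $C_0=162(1-\lambda)^{-2}$.
\end{proof}

\begin{cor}\label{cor:graph}
Let $T$ and $T'$ be families of lifts of $H$ to $\Omega$. Assume that $d(T(g)T(h),T(gh))$ is locally bounded and tends to $0$ pointwise, and that the same holds for $T'$. Let $\theta_n$ be a lift of $a_n\in H'$ such that $d(\theta T(g),T'(g)\theta)$ is locally bounded, and let $e$ be the $\mu$-average of this distance.

Then there is a partial lift $\theta'$ of $a_n$, which agrees with $\theta$ outside a set of measure $2C_0e+o(1)$, such that
\begin{equation}\label{eq:graph}
\int m\{x\in{\rm dom}\,\theta'\mid\theta'T(g)x\text{ is undefined or differs from }T'(g)\theta'x\}\,d\mu(g)\to0.
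\end{equation}
In particular, $\partial({\rm dom}\,\theta')\to0$ for the family $T$.
\end{cor}

\begin{proof}
Since $H$ commutes with $a_n$, the maps $T(g)\times T'(g)$ form a family on $\Omega^{a_n}$. The graph $A$ of $\theta$ has boundary $e$ and satisfies \eqref{eq:onA}. Let $A'$ be given by Lemma \ref{lem:repair}. Let $A''$ consist of the points of $A'$ that are alone in both their row and their column. It is the graph of a partial lift $\theta'$.

If a point of $A$ is not in $A''$, then its row or column meets $A\triangle A'$. Thus $m(A\setminus A'')\leq2m(A\triangle A')$. Comparing $A'$ with its translates in the same way gives $\partial A''\leq4\partial A'$, which is \eqref{eq:graph}.
\end{proof}

For exact actions there is a simpler repair.

\begin{claim}\label{claim:project}
Let a group act on $\Omega$ by lifts of elements that commute with $g$. Let $P$ be the projection of $L^2(\Omega^g)$ onto the functions invariant under the diagonal action. If $A$ is the graph of a partial lift of $g$, then $A^*=\{P1_A>\frac12\}$ is the graph of a partial lift that commutes with the action, and $m(A\triangle A^*)\leq4\|1_A-P1_A\|_2^2$.
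\end{claim}

\begin{proof}
The function $P1_A$ lies in the closed convex hull of the orbit of $1_A$. So it is non-negative, and its row and column sums are at most $1$. The estimate is Chebyshev's inequality.
\end{proof}

\section{\textbf{Simple factors do not almost act on finite sets}}\label{sec:finite}

The next proposition assumes no continuity that is uniform in $n$. For infinite probability spaces it is false, as any non-trivial measure preserving action of $L$ shows.

\begin{prop}\label{prop:finite}
Let $L$ be a simple factor, $(X_n,\nu_n)$ \textbf{finite} probability spaces, and $\sigma_n\colon L\to\Sym(X_n)$ measurable maps. Assume that for all $g,h\in L$,
\[
\|\sigma(g)_*\nu-\nu\|_1\to0\qquad\text{and}\qquad\nu\{x\mid\sigma(g)\sigma(h)x\neq\sigma(gh)x\}\to0.
\]
Then $\nu\{x\mid\sigma(g)x\neq x\}\to0$ for every $g\in L$.
\end{prop}

\begin{proof}
The elements $g$ that satisfy the conclusion form a normal subgroup. By Fact \ref{fact:simple}(1), it suffices to show that this subgroup is infinite.

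If $L$ is a connected Lie group, let $K$ be a maximal compact subgroup. It is connected and infinite. Otherwise, pull $\sigma$ back to $\SL_2(k)$ by Fact \ref{fact:simple}(4), and let $K=\SL_2(\mathfrak o)$, where $\mathfrak o$ is the valuation ring. Let $\varpi$ be a uniformizer, and let $K_r$ be the kernel of reduction modulo $\varpi^r$. Below, \emph{most} $x$ means all $x$ outside a set of measure $o(1)$.

\emph{Step 1: Stabilizers.} For $u\in K$, put
\[
p_x(u)=\Pro_{h\in K}[\sigma(hu)x=\sigma(h)x],\qquad
\delta(x)=\Pro_{g,h\in K}[\sigma(g)\sigma(h)x\neq\sigma(gh)x].
\]
By dominated convergence, $\delta(x)\leq\frac1{100}$ for most $x$. Fix such an $x$. Since $\sigma(g)$ is injective, the events $\sigma(hu)x=\sigma(h)x$ and $\sigma(ghu)x=\sigma(gh)x$ coincide outside probability $2\delta(x)$. They are also independent, because $h$ and $gh$ are. Hence $p_x(u)(1-p_x(u))\leq\delta(x)$. So for \emph{every} $u\in K$, either $p_x(u)\leq\frac1{50}$ or $p_x(u)\geq\frac{49}{50}$.

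The function $1-p_x$ is symmetric and subadditive. It is continuous, because $h\mapsto\sigma(h)x$ takes finitely many values and translation is continuous on $L^1(K)$. Therefore
\[
K(x)=\{u\in K\mid p_x(u)>\tfrac12\}
\]
is an open subgroup of $K$.

Suppose that a fixed $u$ lies in $K(x)$ for most $x$. Then for most $x$ there is $h\in K$ with $\sigma(h)\sigma(u)x=\sigma(hu)x=\sigma(h)x$, and so $\sigma(u)x=x$. If $K$ is connected, then $K(x)=K$ and we are done. In the non-archimedean case, it remains to find a fixed $r_0$ such that $K_{r_0}\subseteq K(x)$ for most $x$.

\emph{Step 2: Conjugation.} Fix $t\in\SL_2(k)$. We claim that for most $x$,
\begin{equation}\label{eq:conj}
u\in K(x)\iff tut^{-1}\in K(\sigma(t)x)\qquad\text{for all }u\in K\cap t^{-1}Kt.
\end{equation}
Let $\delta'(x)$ be the probability, over independent uniform $h,h'\in K$, that the equation
\[
\sigma(h)\sigma(t)x=\sigma(hth'^{-1})\sigma(h')x
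\]
fails. Both sides usually equal $\sigma(ht)x$, so $\int\delta'\,d\nu\to0$. Put $v=tut^{-1}$. The pair $(hv,h'u)$ is also uniform, and $(hv)t(h'u)^{-1}=hth'^{-1}$. Thus, outside probability $2\delta'(x)$, a single permutation carries $\sigma(h')x$ to $\sigma(h)\sigma(t)x$ and carries $\sigma(h'u)x$ to $\sigma(hv)\sigma(t)x$. It follows that $|p_x(u)-p_{\sigma(t)x}(v)|\leq2\delta'(x)$. Together with the gap found in Step 1, this gives \eqref{eq:conj}.

\emph{Step 3: Levels.} Choose six distinct lines in $k^2$, and non-zero nilpotent matrices $N_1,\dots,N_6$ over $\mathfrak o$ with these kernels. Any three of them are linearly independent, as they represent distinct points of a smooth conic. So for distinct $i,j,l$, the map
\[
(y_1,y_2,y_3)\mapsto(1+y_1N_i)(1+y_2N_j)(1+y_3N_l)
\]
is a local analytic isomorphism from $(k^3,0)$ to $(\SL_2(k),1)$. Hence there is an integer $M\geq1$ such that, for all $q\geq M$, any three of the groups $1+\varpi^q\mathfrak oN_i$ generate a group containing $K_{q+M}$.

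Divide the six lines into three pairs. Let $t_i\in\SL_2(k)$ preserve the $i$-th line and its partner, and satisfy $t_iN_it_i^{-1}=\varpi^{2M}N_i$. We can choose the elements attached to the two lines of a pair to be inverse to each other. Put $r_0=3M$, and define the \emph{level} $\ell(x)=\min\{r\geq0\mid K_r\subseteq K(x)\}$.

Let $x$ satisfy \eqref{eq:conj} for all six $t_i$, and assume $r=\ell(x)\geq r_0$. If $\ell(\sigma(t_i)x)\leq r$, then \eqref{eq:conj} gives $1+\varpi^{r-2M}\mathfrak oN_i\subseteq K(x)$. If this happened for three indices, we would get $K_{r-M}\subseteq K(x)$, contrary to the definition of $r$. So at least four of the six $t_i$ strictly raise the level of $x$.

Let $\alpha=\nu\{\ell\geq r_0\}$, and give the pair $(x,t_i)$ weight $\nu(x)$. Among the pairs with $\ell(x)\geq r_0$, those that raise the level have weight at least $4\alpha-o(1)$. Those that lower it have weight at most $2\alpha+o(1)$. The bijection $(x,t)\mapsto(\sigma(t)x,t^{-1})$ preserves weights and sends the first set into the second, both up to $o(1)$. Hence $\alpha\to0$.
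\end{proof}

For a partition $\cP$ of $\Omega$, write $[x]$ for the part that contains $x$.

\begin{cor}\label{cor:partition}
Let $T$ be induced by an asymptotic homomorphism, let $\cP$ be finite measurable partitions of $\Omega$, and let $L$ be a simple factor of $G$. Assume that for every $g\in L$ there are partial injections $\sigma(g)$ of $\cP$ with $[T(g)x]=\sigma(g)[x]$ outside measure $o(1)$. Then for every $g\in L$, we have $[T(g)x]=[x]$ outside measure $o(1)$.
\end{cor}

\begin{proof}
Partial injections extend to permutations. Take $\sigma(g)$ to be the first permutation of $\cP$, in some fixed order, that minimizes the error. This is measurable in $g$. Let $\nu$ be the law of $[x]$. The assumptions of Proposition \ref{prop:finite} follow from \eqref{eq:almost} and the invariance of $m$.
\end{proof}

\section{\textbf{The ergodic case}}\label{sec:ergodic}

Fix $a\in H'$ that is ergodic on $B$. It exists by Fact \ref{fact:simple}(3), since $G$ has at least two factors.

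\subsection{Uniform almost actions of $\ZZ$}

\begin{lem}\label{lem:Z}
Let $0<\eta<\frac14$. For $k\in\ZZ$, let $\theta_k$ be a lift of $a^k$ to $B\times V$, and assume that $d(\theta_j\theta_k,\theta_{j+k})\leq\eta$ for all $j,k$. Then there are a set $V'\supseteq V$ with $|V'|\leq|V|/(1-\sqrt\eta)$, and a lift $\Theta$ of $a$ to $B\times V'$, such that
\[
m\{x\in B\times V\mid\Theta^kx\neq\theta_kx\}\leq25\sqrt\eta\qquad\text{for all }k\in\ZZ.
\]
\end{lem}

\begin{proof}
For a bounded sequence $(f_k)_{k\in\ZZ}$ in $L^\infty(B)$, let $\Mean_kf_k$ be the weak-$*$ limit of its symmetric Ces\`aro averages along a fixed free ultrafilter. This operation is positive, unital, $L^\infty(B)$-linear and invariant under shifting $k$. It commutes with translation by $a$. We apply it to countably many sequences only.

Call $\{j\}\times V$ the $j$-th \emph{layer} of $\ZZ\times V$. For $p=(j,v)$, let $p_k(b)=\theta_{k-j}(a^jb,v)$, a point lying over $a^kb$. For almost every $b$,
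\[
\rho_b(p,q)=\big(\Mean_k1_{\{p_k\neq q_k\}}\big)(b)
\]
is a pseudometric on $\ZZ\times V$, in which distinct points of one layer are at distance $1$. The shift $\tau(j,v)=(j-1,v)$ satisfies $(\tau p)_k(ab)=p_{k+1}(b)$. Hence $\rho_{ab}(\tau p,\tau q)=\rho_b(p,q)$.

Let $\chi^p_j(b)$ be $1$ if the $j$-th layer has a point at $\rho_b$-distance less than $\frac1{10}$ from $p$, and $0$ otherwise. Call $p$ \emph{central at} $b$ if $(\Mean_j\chi^p_j)(b)>1-\sqrt\eta$. Since $1-\sqrt\eta>\frac12$, two central points are both near some common layer. So their distance is less than $\frac15$ or more than $\frac45$. Being at distance less than $\frac15$ is thus an equivalence relation on central points.

Inequivalent central points cannot be near the same point of a layer. So the sum of $\chi_j^p(b)$ over inequivalent central points $p$ is at most $|V|$. Taking means, there are at most $|V|/(1-\sqrt\eta)$ classes. The shift maps the classes at $b$ bijectively onto those at $ab$, so their number is constant by ergodicity. Let $W\to B$ be the bundle of classes, and let $\Theta$ be the bijection of $W$ induced by $\tau$.

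Let $x=(b,v)$, and write $\theta_jx=(a^jb,v')$. The points $p=(0,v)$ and $q=(j,v')$ have $p_k(b)=\theta_kx$ and $q_k(b)=\theta_{k-j}\theta_jx$. So the average of $\rho_b(p,q)$ over $x$ is at most $\eta$, and $\rho_b(p,q)<\frac1{10}$ outside measure $10\eta$. This holds for every $j$. By Markov's inequality, $(0,v)$ is central at $b$ outside measure $10\sqrt\eta$. When it is central, let $\iota(x)\in W$ be its class.

The partial map $\iota$ is injective, and $\Theta^j\iota(x)=\iota(\theta_jx)$ outside measure $20\sqrt\eta+10\eta\leq25\sqrt\eta$. If $W$ has fewer than $|V|$ sheets, add copies of $B$ on which $\Theta$ acts as $a$. Finally, identify $W$ with $B\times V'$ by a fiberwise bijection that extends $\iota^{-1}$.
\end{proof}

\subsection{From almost actions to actions}
Call an asymptotic homomorphism \emph{$H$-ergodic} if every sequence of sets $A\subseteq\Omega$ with $\partial A\to0$ satisfies $m(A)(1-m(A))\to0$. Adding $o(|V|)$ fixed points to $V$ does not affect this property.

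\begin{prop}\label{prop:ergodic}
If $\varphi$ is an $H$-ergodic asymptotic homomorphism, then $\Defect(\varphi|_S)\to0$.
\end{prop}

\begin{proof}
Throughout, $n$ is large.

\emph{Step 1: A lift whose powers almost commute with $H$.} For a lift $\theta$ of a power of $a$, let
\[
e(\theta)=\int d(\theta T(g),T(g)\theta)\,d\mu(g).
\]
This quantity is subadditive and invariant under inversion. If $e(\theta)\leq1/(4C_0)$, then Corollary \ref{cor:graph} gives a partial lift whose domain has measure at least $\frac12-o(1)$ and boundary $o(1)$. By $H$-ergodicity the domain has measure $1-o(1)$. Extend the partial lift to a lift $\hat\theta$. Then
\[
e(\hat\theta)\leq\eta_n,\qquad d(\theta,\hat\theta)\leq2C_0e(\theta)+\eta_n,
\]
with $\eta_n\to0$. The argument applies to every sequence of powers of $a$ and of their lifts, so one sequence $\eta_n$ works for all such $\theta$. By \eqref{eq:almost}, we may also assume $e(T(a))\leq\eta_n$.

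Call $\theta$ \emph{good} if $e(\theta)\leq\eta_n$. The set on which two good lifts of the same element agree has boundary at most $2\eta_n$. So their distance is either $o(1)$ or $1-o(1)$, again uniformly. Call them equivalent in the first case. The product of two good lifts is within $o(1)$ of a good lift, which is unique up to equivalence. Hence the equivalence classes form a group. Let $\theta_k$ represent the $k$-th power of the class of $T(a)$. Then $\sup_{j,k}d(\theta_j\theta_k,\theta_{j+k})\to0$.

Add $o(|V|)$ fixed points to $V$, as required by Lemma \ref{lem:Z}. We obtain a lift $\Theta$ of $a$ with $\sup_ke(\Theta^k)\to0$. By Remark \ref{rem:spread}, applied to arbitrary sequences $k=k_n$,
\begin{equation}\label{eq:commute}
\sup_{k\in\ZZ}d(\Theta^kT(g),T(g)\Theta^k)\to0\qquad\text{uniformly on compact subsets of }H.
\end{equation}

\emph{Step 2: A giant component.} Since $a$ is ergodic, a $\Theta$-invariant set has fibers of constant size. So $\Omega$ splits into at most $|V|$ ergodic components of $\Theta$. Let $\cP$ be this partition.

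For $g\in H$, apply Claim \ref{claim:project} to the graph of $T(g)$ and the group $\langle\Theta\rangle$. By \eqref{eq:commute}, we get a partial lift $U(g)$ that commutes with $\Theta$ and agrees with $T(g)$ outside measure $o(1)$, uniformly on compact sets. Its domain is a union of components, and it maps components onto components.

Corollary \ref{cor:partition} now gives $[T(g)x]=[x]$ outside measure $o(1)$, for every $g\in H$. Thus all unions of components have boundary $o(1)$. By $H$-ergodicity, one component $W$ has measure $1-o(1)$.

\emph{Step 3: An action of $H$.} Let $Q$ present $H$. For $g\in Q$, the domain and the range of $U(g)$ contain $W$, and $U(g)W=W$. Two lifts of the same element to $W$ which commute with $\Theta$ agree either everywhere or nowhere. With \eqref{eq:almost}, this shows that
\[
U(g)U(h)=U(gh)\quad\text{on }W,\qquad\text{whenever }g,h,gh\in Q.
\]
So $U|_Q$ extends to an action of $H$ on $W$ by lifts, which we still call $U$. By the mean ergodic theorem, $U(g)$ depends on $g\in Q$ in a Borel way. Hence $U$ is a continuous homomorphism into the group of lifts. It agrees with $T$ outside measure $o(1)$, uniformly on compact sets.

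As $H$ is ergodic on $B$, this action has finitely many ergodic components, each with fibers of constant size. By $H$-ergodicity, one of them has measure $1-o(1)$. Replace $W$ by it.

\emph{Step 4: An action of $G$.} Let $Q'$ present $H'$, and let $g\in Q'$. The part of the graph of $T(g)$ that lies in $W\times W$ has boundary $o(1)$ under the diagonal action of $U(H)$, uniformly in $g$. By Fact \ref{fact:T} and Claim \ref{claim:project}, it is within $o(1)$ of the graph of a partial lift $U(g)$ that commutes with $U(H)$. By ergodicity, $U(g)$ is defined on all of $W$. It is Borel in $g$, because the projection $P$ is the limit of the averages over $\mu^r$.

Two lifts of the same element which commute with $U(H)$ agree everywhere or nowhere. So, as in Step 3, these maps extend to a continuous action of $H'$, and this action commutes with $U(H)$.

The bundle $\Omega\setminus W$ is a disjoint union of copies of $B$. Let $G$ act on each of them in the standard way. We have obtained a continuous action $U$ of $G$ on $\Omega$ by lifts, with $d(U(g),T(g))\to0$ for every $g\in G$.

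\emph{Step 5: An action of $\Gamma$.} The action $U$ is given by a measurable cocycle $G\times G/\Gamma\to\Sym(V)$. Every such cocycle is cohomologous to $\psi\circ c$ for a homomorphism $\psi\colon\Gamma\to\Sym(V)$ \cite[4.2.13 and B.9]{Zi}. That is, there is a fiberwise bijection $F\colon\Omega\to V$ with
\[
F(U(g)(b,v))=\psi(c(g,b))F(b,v).
\]
Claim \ref{claim:descent} gives $j\in\Sym(V)$ with $d_h(\varphi(\gamma),j^{-1}\psi(\gamma)j)\to0$ for all $\gamma$.
\end{proof}

\section{\textbf{Proving stability}}\label{sec:stability}

Let $\varphi$ be any asymptotic homomorphism, and let $T$ be induced by it. For a measurable map $F$ from $\Omega$ to a finite set, put
\[
\partial F=\int m\{x\mid F(T(g)x)\neq F(x)\}\,d\mu(g).
\]
For a partition $\cP$, let $\partial\cP$ be this quantity for $F(x)=[x]$.

\begin{claim}\label{claim:kun}
There are $\kappa>0$ and finite partitions $\cP$ of $\Omega$, with $\partial\cP\to0$, such that every $F$ as above agrees with a map that is constant on the parts of $\cP$, outside measure $\kappa^{-1}(\partial F+\partial\cP)$.
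\end{claim}

\begin{proof}
Take $\kappa<\min\{\frac{1-\lambda}2,\frac1{20C_0}\}$, and call $A$ a \emph{bottleneck} if $\partial A<\kappa m(A)$. The projection of a bottleneck to $B$ has measure more than $\frac12$. Otherwise, applying \eqref{eq:cheeger} to the superlevel sets of the fiber size of $A$ would give $\partial A\geq\frac{1-\lambda}2m(A)$. In particular, a bottleneck has measure at least $1/(2|V|)$.

Let $Q_1\subseteq Q_2\subseteq\dots$ be the powers of a compact generating neighborhood of $H$, and put
\[
D(x)=\sum_i2^{-i}\Pro_{g,h\in Q_i}[T(g)T(h)x\neq T(gh)x].
\]
Choose $\eps_n>0$ with $\int D\,dm\leq\eps_n^2\to0$. Call $A$ \emph{clean} if $\int_AD\,dm\leq\eps_nm(A)$. Apply Lemma \ref{lem:repair} with the measure $m/m(A)$. We find $\eta_n\to0$ such that, for large $n$, every clean bottleneck $A$ admits a set $A'$ with
\[
\partial A'\leq\eta_nm(A),\qquad m(A\triangle A')\leq\tfrac1{10}m(A).
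\]
If $A$ is not clean, put $A'=A$.

Start with $\Omega_1=\Omega$. As long as $\Omega_i$ contains a bottleneck, let $\beta_i$ be the infimum of the measures of the bottlenecks in it, and choose one, $A_i$, with $m(A_i)\leq1.1\beta_i$. Put $P_i=A_i'\cap\Omega_i$ and $\Omega_{i+1}=\Omega_i\setminus P_i$. We have $0.9\,m(A_i)\leq m(P_i)\leq1.1\,m(A_i)$, so the process stops. Let $\cP$ consist of the sets $P_i$ and the final remainder.

If two points lie in different parts, and $P_i$ is the first part to contain one of them, then $A_i'$ contains exactly one of them. The sets $A_i$ that are not clean are disjoint, and have total measure at most $\eps_n$. Hence
\[
\partial\cP\leq2\sum_i\partial A_i'\leq3\eta_n+2\eps_n.
\]

Since $m(P_i)/2<\beta_i$, no part contains a bottleneck of at most half its measure. Given $F$, cut each part into the level sets of $F$. In each part, every piece $A$ except a largest one has $m(A)\leq\kappa^{-1}\partial A$. The boundaries of all the pieces sum to at most $\partial F+\partial\cP$.
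\end{proof}

\begin{thm}\label{thm:stable}
If $f_n\colon S\to\Sym(V_n)$ satisfy $\defect(f_n)\to0$, then $\Defect(f_n)\to0$.
\end{thm}

\begin{proof}
Extend $f$ to an asymptotic homomorphism $\varphi$, and let $\cP$ be given by Claim \ref{claim:kun}.

Let $g\in H'$. Since $T(g)$ almost commutes with $T(H)$, the map $F(x)=[T(g)x]$ has $\partial F\to0$. So there is $\sigma(g)\colon\cP\to\cP$ with $[T(g)x]=\sigma(g)[x]$ outside measure $o(1)$. The parts $P$ with $\sigma(g^{-1})\sigma(g)P=P$ have total measure $1-o(1)$, and $\sigma(g)$ is injective on them. Corollary \ref{cor:partition}, applied to each simple factor of $H'$, gives
\[
m\{x\mid[T(g)x]\neq[x]\}\to0.
\]
For $g\in H$, the same follows from $\partial\cP\to0$ and Remark \ref{rem:spread}. So it holds for all $g\in G$.

Apply Claim \ref{claim:descent} to $x\mapsto[x]$, with the trivial action on $\cP$. We get a partition of $V$ into sets $Y$, almost preserved by every $\varphi(\gamma)$, such that $\{B\times Y\}$ agrees with $\cP$ outside measure $o(1)$. Change each $\varphi(\gamma)$ on $o(|V|)$ points so that it preserves every $Y$. This changes $T$ by $o(1)$, uniformly on compact sets. By Claim \ref{claim:kun}, uniformly in $A\subseteq\Omega$,
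\begin{equation}\label{eq:pieces}
\sum_Y\min\{m((B\times Y)\cap A),\,m((B\times Y)\setminus A)\}\leq\kappa^{-1}\partial A+o(1).
\end{equation}

Let $m_Y$ be the probability measure on $B\times Y$, and $\partial_Y$ the corresponding boundary. Enumerate $\Gamma\times\Gamma$ as $(\gamma_i,\gamma_i')$, and put
\begin{align*}
\eps(Y)={}&\sup_{A\subseteq B\times Y}\big(\min\{m_Y(A),1-m_Y(A)\}-\kappa^{-1}\partial_YA\big)\\
&+\sum_i2^{-i}d_h\big(\varphi(\gamma_i\gamma_i')|_Y,\varphi(\gamma_i)\varphi(\gamma_i')|_Y\big).
\end{align*}
Both terms are non-negative. Apply \eqref{eq:pieces} to a union of sets that nearly attain the suprema. This shows that the average of $\eps(Y)$, with weights $|Y|/|V|$, tends to $0$. After discarding sets $Y$ of total weight $o(1)$, we have $\max_Y\eps(Y)\to0$.

Now any choice of one remaining $Y$ for each $n$ gives an $H$-ergodic asymptotic homomorphism. Choose the one with the largest global defect. By Proposition \ref{prop:ergodic}, the global defects of the remaining sets tend to $0$ uniformly. Correct $\varphi$ on each of them, and use the trivial action on the discarded sets. The disjoint union of these actions shows that $\Defect(f)\to0$.
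\end{proof}

\section{\textbf{The linear rate}}\label{sec:linear}

We compare an almost action with an action that is nearly closest to it, and rescale the measure so that their difference has size about $1$. If the rate is not linear, the almost action becomes exact on this scale. Property (T) then produces a much closer action.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that no constant works. Then there are $f=f_n\colon S\to\Sym(V)$ with $\delta=\Defect(f)>0$ and $\defect(f)/\delta\to0$. By Theorem \ref{thm:stable}, $\delta\to0$. Choose an action $\psi$ on a set $Z\supseteq V$ with $d_h(f,\psi|_S)\leq2\delta$. In particular $|Z|/|V|\to1$. Extend $f$ by the identity on $Z\setminus V$, and then to $\varphi\colon\Gamma\to\Sym(Z)$ by our fixed shortest words. Give each point of $Z$ the weight
\[
w=\frac1{\delta|Z|}.
\]
For fixed $\gamma,\gamma'$, the points at which $\varphi(\gamma\gamma')\neq\varphi(\gamma)\varphi(\gamma')$ have total weight $O(\defect(f)/\delta)=o(1)$. The same bound holds for the difference between $f$ and $\varphi|_S$.

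\emph{Step 1: Induction.} Let $D\subseteq Z$ be the set on which $f$ and $\psi$ differ for some generator or inverse generator. Then $w|D|\leq4|S|$. On a $\psi$-invariant set $O$, the permutations $\varphi(\gamma)$ and $\psi(\gamma)$ differ on at most $|\gamma||D\cap O|$ points.

Let $T$ and $U$ be induced on $\Omega=B\times Z$ by $\varphi$ and $\psi$, respectively. Then $U$ is an action, and
\begin{equation}\label{eq:TU}
m\{x\in B\times O\mid T(g)x\neq U(g)x\}\leq I(g)\,w|D\cap O|.
\end{equation}
The weight on which $\varphi(\gamma\gamma')\neq\varphi(\gamma)\varphi(\gamma')$ is at most $2(|\gamma|+|\gamma'|)w|D|$. By Claim \ref{claim:integrable} and dominated convergence, $d(T(g)T(h),T(gh))$ is locally bounded and tends to $0$ for all $g,h\in G$.

\emph{Step 2: Intertwining $H$.} Apply Corollary \ref{cor:graph} to the pair $(U,T)$ and the identity map. We get a partial lift $\theta$ of $1\in G$ that intertwines $U$ with $T$ in the sense of \eqref{eq:graph}. The set $N$ on which $\theta$ is undefined or differs from the identity has bounded measure.

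For $g\in G$, let $E_g$ be the set of $x$ for which the equation $\theta U(g)x=T(g)\theta x$ fails or has an undefined side. Then
\begin{equation}\label{eq:E}
E_g\subseteq N\cup U(g)^{-1}N\cup\{T(g)\neq U(g)\},
\end{equation}
so $m(E_g)$ is locally bounded.

Let $g\in H'$. For $x\notin E_g$ and $h\in H$, consider the equalities
\[
\theta U(g)U(h)x=T(h)\theta U(g)x=T(h)T(g)\theta x=T(g)T(h)\theta x=T(g)\theta U(h)x.
\]
They all hold outside a set of pairs $(x,h)$ of $(m\times\mu)$-measure $o(1)$. Therefore $\partial E_g\to0$, where the boundary is taken with respect to the action $U$.

\emph{Step 3: Intertwining $G$.} Let $Q'$ present $H'$. Let $Z_0$ be the union of the $\psi$-orbits $O$ that satisfy
\[
m(N\cap(B\times O))\leq\tfrac18w|O|\qquad\text{and}\qquad|D\cap O|\cdot\sup_{Q'}I\leq\tfrac14|O|.
\]
By Markov's inequality, $w|Z\setminus Z_0|$ is bounded. For $g\in Q'$ and such an orbit $O$, \eqref{eq:TU} and \eqref{eq:E} show that $E_g$ occupies at most half of $B\times O$. The action of $H$ on $B\times O$ is ergodic. Summing \eqref{eq:cheeger} over these orbits gives
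\[
\ell(g):=m(E_g\cap(B\times Z_0))\leq\tfrac2{1-\lambda}\,\partial E_g\to0\qquad\text{for }g\in Q'.
\]
The case $g=1$ says that $\theta$ is defined on $B\times Z_0$ outside measure $o(1)$. So \eqref{eq:graph} gives $\int\ell\,d\mu\to0$. We also have $\ell(gh)\leq\ell(g)+\ell(h)+d(T(g)T(h),T(gh))$. By Remark \ref{rem:spread}, $\ell\to0$ pointwise on $H$, and hence on $G$.

Extend $\theta$ to a lift. Apply Claim \ref{claim:descent} to its $Z$-coordinate, with source $(Z_0,\psi)$ and target $(Z,\varphi)$. We get an injection $j\colon Z_0\to Z$ such that, for every $\gamma$, we have $j\psi(\gamma)=\varphi(\gamma)j$ outside weight $o(1)$.

\emph{Step 4: A closer action.} On $j(Z_0)$, the map $f$ agrees with the action $j\psi j^{-1}$ outside weight $o(1)$. So the set $Y=Z\setminus j(Z_0)$, which has bounded weight, is preserved by the generators up to weight $o(1)$. Complete their restrictions to permutations of $Y$. These satisfy the relations outside weight $o(1)$.

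Pass to a subsequence along which $w|Y|$ converges. If the limit is $0$, give $Y$ the trivial action. Otherwise the local defect on $Y$ tends to $0$. In that case Theorem \ref{thm:stable} corrects $f$ on $Y$ by adding and changing $o(|Y|)$ points, which have weight $o(1)$.

In both cases we get an action $\psi'$ on a set $Z'\supseteq Z$, with $w|Z'\setminus Z|\to0$, that agrees with $f$ outside weight $o(1)$. Since $f$ is trivial on $Z\setminus V$, the action $\psi'$ fixes all of $Z\setminus V$ except for weight $o(1)$. Delete these fixed points. What remains is an action on a set containing $V$, and its distance from the original $f$ is
\[
o\Big(\frac1{w|V|}\Big)=o(\delta).
\]
This contradicts $\Defect(f)=\delta$.
\end{proof}

\section{\textbf{Examples and remaining cases}}\label{sec:examples}

\begin{proof}[Proof of Corollary \ref{cor:examples}]
Let $\mathbf G$ be a simply connected, absolutely almost simple group over a number field. Let $\Sigma$ be a finite set of places containing the archimedean ones. The group of $\Sigma$-integral points of $\mathbf G$ is a finitely presented lattice in the product of the non-compact completions of $\mathbf G$ at $\Sigma$. It is irreducible by strong approximation; see \cite{PR} for these facts. So Theorem \ref{thm:main} applies when at least two of these completions are non-compact and one of the non-compact ones has property (T).

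In (1), having infinitely many units means that $|\Sigma|\geq2$, and every completion has rank at least $2$. In (3), the form $x_1^2+\dots+x_4^2-x_5^2$ has Witt index $2$ over $\mathbb Q_p$, so the $p$-adic factor has property (T). The real factor does not have it, and hence neither does the lattice. Item (2) follows directly from Theorem \ref{thm:main}, because $\SP(k,1)$ has property (T) for $k\geq2$ \cite{BHV}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sofic}]
Let $\widetilde G$ be the $q$-fold cover, and let $\widetilde\Gamma$ be the preimage. It is a finitely presented irreducible lattice in $\widetilde G\times\SP_{2g}(\mathbb Q_p)$, so it is stable. By Deligne's theorem \cite{De}, every finite quotient of the preimage of $\SP_{2g}(\ZZ)$ kills the element $2$ of the central subgroup $\ZZ/q\ZZ$. So $\widetilde\Gamma$ is not residually finite. A group that is both stable and sofic is residually finite \cite{BL}.
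\end{proof}

Our proof needs both a Kazhdan subgroup of $G$ and an unbounded element that commutes with it. It therefore does not settle the stability of $\SL_3(\ZZ)$ or of $\SP_4(\ZZ)$, and it says nothing about products with no Kazhdan factor. The constant $C$ is obtained by contradiction, and we have no explicit bound for it.

\end{document}
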